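# Cheat-Sensitive Quantum Commitments: Impossibility, and Optimal Deterrence via Fines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two mistrustful parties with a quantum channel and unlimited computing power. Secure bit commitment is impossible in this setting, and Aharonov, Ta-Shma, Vazirani and Yao asked for the next best thing: a *cheat-sensitive* commitment, in which neither party can gain any advantage without some risk of being caught.

We prove that no such protocol exists in the standard model of finitely many finite-dimensional messages. The same holds for coin flipping.

We then determine how well cheating can be deterred when a party who is caught pays a fine $\Lambda$. For coin flipping, we show that Kitaev's inequality is the only constraint, for arbitrary families of payoffs. In particular, the optimal cheating value is exactly $\sqrt{\Lambda^2+\Lambda+1/2}-\Lambda$. For bit commitment, it is $\frac12+\frac{3}{8\Lambda}+O(\Lambda^{-2})$.

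## 1 Introduction

We consider a sender, Alice, who wishes to commit to a bit now and reveal it to a receiver, Bob, later. Bob should not learn the bit early, and Alice should not be able to change it. Mayers [May97] and Lo and Chau [LC97] showed that quantum communication cannot provide both guarantees against unbounded parties.

Quantum measurements leave traces, however, so one can hope to *detect* cheating that cannot be prevented. Aharonov, Ta-Shma, Vazirani and Yao [ATVY00] and Hardy and Kent [HK04] formalized this hope. A commitment is *sealing* if Bob risks detection whenever he learns anything, and *binding* if Alice risks detection whenever she influences the bit after committing. The bit escrow of [ATVY00] has either property, depending on which party is challenged. Its authors left open whether one protocol can have both.

Cheat-sensitive commitment has often been regarded as achievable (see, e.g., [Moc07, BCWW24]). But Ishizaka [Ish08] gave attacks on the candidates of [ATVY00, HK04], and posed the question again, together with its analogue for coin flipping. We answer both questions negatively.

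This leaves a quantitative question. Suppose that a successful cheater earns $1$, an unsuccessful one earns $0$, and one who is caught pays $\Lambda$, as in [ABDR04, Moc07]. Honest play is worth $1/2$. How much more must cheating be worth? In outline, we prove the following.

- No bit commitment protocol is both sealing and binding. In every coin flipping protocol, some party can bias the coin with zero probability of detection (Theorem 4.1).
- A collection of upper bounds on the cheaters' payoffs in coin flipping is achievable, up to arbitrarily small error, if and only if it is consistent with Kitaev's inequality (Theorem 4.2).
- For every $\Lambda\ge0$, the optimal cheating value for strong coin flipping is $\sqrt{\Lambda^2+\Lambda+1/2}-\Lambda$. A single family of protocols approaches it for all $\Lambda$ (Theorem 4.3).
- The optimal cheating value for bit commitment is $\frac12+\frac3{8\Lambda}+O(\Lambda^{-2})$ (Theorem 4.4).

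For large fines, the optimal advantage in coin flipping is thus about $1/(8\Lambda)$. The protocol of [ABDR04] guarantees $O(1/\sqrt\Lambda)$, and to our knowledge the exact value was known only for $\Lambda=0$ [Kit03, CK09].

### 1.1 Brief Technical Overview

The impossibility proof considers small deviations that keep the honest party's state inside the support of the state she would hold anyway. No test that honest parties always pass can detect them. These deviations form a linear space, and we call an observable *fixed* if none of them changes its expectation. An induction over the messages shows that a fixed observable of Alice and a fixed observable of Bob are always uncorrelated. The two outputs of a coin flip are perfectly correlated, so they cannot both be fixed.

For the positive results we use the point games of Kitaev and Mochon. A point game in the plane controls one payoff for each party. We control many payoffs with one protocol by arranging them in a chain and playing in higher dimension, with one coordinate for each link. By duality, the game exists if a certain inequality holds for all functions that are operator monotone in each variable. We prove that inequality by analytic continuation.

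Point games can also be run backwards. The reverse of a coin flip lets both parties test a shared entangled pair, and this supplies the reveal phase of our commitment.

### 1.2 Related Work

The closest works are [ATVY00, HK04, Ish08], discussed above. Jakoby, Liśkiewicz and Mądry [JLM06] also claim a protocol that is both sealing and binding. Theorem 4.1 contradicts that claim, as it does the claim of [HK04]. The difficulty in [JLM06] can be seen directly. Its sealing test concerns only a dummy transfer, independent of the transfer carrying the bit. A receiver who follows the protocol coherently can measure the latter without risk, and the Mayers–Lo–Chau argument then applies.

Earlier negative results are more restricted. Mochon [Moc04] ruled out a detection probability *linear* in the advantage, whereas Theorem 4.1 rules out every positive function of it. He [He15] showed, for a class of protocols, that the receiver can learn something and escape with probability at least $1/2$. Spekkens and Rudolph [SR02] observed that their coin flipping protocols cannot be fully cheat sensitive against both parties.

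Without fines, much more is known. Mochon [Moc07] constructed weak coin flipping with arbitrarily small bias (see also [ACG+16]). From it, Chailloux and Kerenidis obtained optimal strong coin flipping [CK09] and bit commitment [CK11]. Hänggi and Wullschleger [HW11] determined the achievable probabilities of forcing each outcome. These results do not distinguish losing from being caught. Arora, Miller, Morales and Sikora [AMMS25] study fines as a way to make *weak* coin flipping more efficient.

We borrow several techniques. The semidefinite programs of Section 2.3 are Kitaev's [Kit03, ABDR04]. Point games, their duality with operator monotone functions, and the use of a catalyst are due to Kitaev and Mochon [Moc07]. We prove the versions we need. Complex analysis was applied to point games by Miller [Mil20], for round lower bounds. The qutrit states of Section 3 come from [Amb04, SR01].

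### 1.3 Roadmap

Section 2 sets up the model. Section 3 examines a strawman commitment, and Section 4 states the results. Section 5 proves impossibility. Section 6 treats coin flipping, and Section 7 treats commitments with fines. One analytic lemma is proved in Appendix A.

## 2 Preliminaries

### 2.1 Protocols

We use the standard model [ABDR04, Moc07]. The parties start uncorrelated and send a bounded number of messages, one at a time. Honest parties have finite-dimensional registers. A cheater may perform arbitrary operations outside the honest party's laboratory. An honest party outputs $\bot$ to report cheating, which includes a missing or malformed message.

As usual, we purify the honest parties, who keep records of their coins and measurements. At each step $t=1,\dots,T$, one party applies an isometry $U_t$ and sends a register $M$. The honest joint state $\psi_t$ is then pure, and we denote its reduced states by $\alpha_t$ (Alice) and $\beta_t$ (Bob). Outputs come from final local projective measurements. Purification does not change what a cheater can achieve.

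### 2.2 Commitments, Coins, and Fines

A *bit commitment* has a commit phase and a reveal phase. Alice has an input bit $b$. If both parties are honest, Bob outputs $b$ and Alice accepts. A cheating strategy is *undetectable* if the honest party outputs $\bot$ with probability zero.

**Definition 2.1 (Sealing and Binding [ATVY00, HK04]).** A commitment is *sealing* if every undetectable strategy of Bob that guesses a uniformly random $b$ at the end of the commit phase is right with probability $1/2$. It is *binding* if any two undetectable strategies of Alice that agree during the commit phase give the same distribution of Bob's output.

Let $p=(p_0,p_1)$ be a distribution with $p_0,p_1>0$. A *$p$-coin* is a protocol without inputs in which honest parties output a common bit $c\sim p$. It is *fair* if $p$ is uniform. For a payoff vector $x\in\mathbb R_{\ge0}^2$, let
$$\mathrm{val}_B(x)=\max_{\text{Bob's strategies}}\ \sum_c x(c)\Pr[\text{Alice outputs }c],$$
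and define $\mathrm{val}_A(y)$ symmetrically. Products and quotients of vectors are taken entrywise. We write $\mathbb E[x]=\sum_c p_cx(c)$, and $\mathbf 1$ for an all-ones vector.

**Definition 2.2 (Fines).** With fine $\Lambda$, a cheater receives $-\Lambda$ if the honest party outputs $\bot$. Otherwise the cheater receives $1$ for a win and $0$ for a loss.

- In a fair coin, the cheater chooses a bit in advance, and wins if the honest party outputs it.
- In a commitment, Bob wins if he guesses a uniformly random $b$ at the end of the commit phase. Alice is given a uniformly random target after the commit phase, and wins if Bob outputs it.

The *value* of a protocol is the largest expected payoff available to either cheater. We let $\mathrm{CF}(\Lambda)$ and $\mathrm{BC}(\Lambda)$ be the infimum of the value over fair coins and over commitments, respectively.

### 2.3 Cheating as a Semidefinite Program

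We describe cheating against Alice. The other case is symmetric. Everything here also applies to a consecutive segment of a protocol.

**Fact 2.3 ([Kit03, ABDR04]).** *Suppose Alice is honest and starts in a state $\rho_0$ whose purification Bob holds. By sending well-formed messages, Bob can make her successive states equal to density operators $\rho_1,\dots,\rho_T$ if and only if*
$$\rho_t=\operatorname{Tr}_M(U_t\rho_{t-1}U_t^\dagger)\ \text{ when she sends},\qquad \operatorname{Tr}_M\rho_t=\rho_{t-1}\ \text{ when she receives}.\tag{1}$$

Let $X'\succeq0$ act on Alice's final registers. A *certificate* for $X'$ is the first term $X_0$ of a sequence of positive definite operators with $X_T\succeq X'$ and
$$X_{t-1}\succeq U_t^\dagger(X_t\otimes I_M)U_t\ \text{ when she sends},\qquad X_{t-1}\otimes I_M\succeq X_t\ \text{ when she receives}.$$
These constraints are dual to (1), and are strictly feasible. By strong duality, the largest value of $\operatorname{Tr}(X'\rho_T)$ that Bob can achieve is the infimum of $\operatorname{Tr}(X_0\rho_0)$ over certificates. Note that $I$ is a certificate for $I$.

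**Lemma 2.4 (Kitaev).** *Let $\mathcal U$ be the honest isometry of a segment. If $X$ is a certificate for $X'$ on Alice's side and $Y$ is a certificate for $Y'$ on Bob's, then*
$$X\otimes Y\succeq\mathcal U^\dagger(X'\otimes Y')\,\mathcal U.$$
*In particular, every $p$-coin satisfies $\mathrm{val}_B(x)\,\mathrm{val}_A(y)\ge\mathbb E[xy]$.*

*Proof.* When Alice sends, $X_{t-1}\otimes Y_{t-1}\succeq U_t^\dagger(X_t\otimes I_M\otimes Y_{t-1})U_t\succeq U_t^\dagger(X_t\otimes Y_t)U_t$. Bob's steps are symmetric, and we compose these inequalities. For a whole protocol, $X$ and $Y$ are scalars, and strong duality gives the last claim. ∎

### 2.4 Operator Monotone Functions

A function $f:(0,\infty)\to\mathbb R$ is *operator monotone* if $Z\succeq Z'\succ0$ implies $f(Z)\succeq f(Z')$ for matrices of every size.

**Theorem 2.5 (Löwner; see [Bha97, Chapter V]).** *A function $f$ is operator monotone if and only if it extends holomorphically to $\mathbb C\setminus(-\infty,0]$ with $\operatorname{Im}f\ge0$ on the upper half-plane. The nonnegative operator monotone functions are exactly those of the form*
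$$f(x)=c_0+c_1x+\int_{(0,\infty)}\frac{x(1+\ell)}{x+\ell}\,dm(\ell),\tag{2}$$
*where $c_0,c_1\ge0$ and $m$ is a finite positive measure.*

By (2), if $f\ge0$ is operator monotone, then $f$ is concave and $xf(1/x)$ is operator monotone.

A function on $(0,\infty)^d$ is *separately operator monotone* (SOM) if it is operator monotone in each variable when the others are held constant. Such a function is increasing and continuous in each variable, and hence jointly continuous.

## 3 Strawman Cheat-Sensitive Commitments

The following template reduces commitment to checking an entangled pair. A *$p$-test* is a protocol in which each party starts with one qubit, and finally accepts or outputs $\bot$. Honest parties who start with $\sum_c\sqrt{p_c}\,|c\rangle|c\rangle$ must always accept.

**Definition 3.1 (Qutrit Commitment).** Fix a $p$-test with $p$ uniform.

*Commit phase:*
- Alice prepares the qubit–qutrit state $(|0\rangle|b\rangle+|1\rangle|2\rangle)/\sqrt2$ and sends the qutrit.

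*Reveal phase:*
- Alice announces $b$.
- Bob measures whether the qutrit is $|1-b\rangle$, and outputs $\bot$ if so. Otherwise he converts it to a qubit by $|b\rangle\mapsto|0\rangle$, $|2\rangle\mapsto|1\rangle$.
- The parties run the test. Bob outputs $b$ if he accepts.

**Example 3.2 (One-sided tests fail).** Suppose Alice sends her qubit and Bob checks the pair. Then Bob is never checked. He can measure the qutrit at once and guess $b$ with probability $3/4$. Suppose instead that Bob sends his qubit and Alice checks the pair. Then Alice can commit by sending $|2\rangle$, and later announce either bit.

A natural repair is to flip a coin to decide who checks. But the coin must itself come from a protocol, and a cheater can correlate the two attacks [ATVY00, Ish08]. We will see that no test removes the problem entirely, although a suitable test makes the template asymptotically optimal under fines.

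## 4 Cheat Sensitivity and Deterrence

We begin with the negative result.

**Theorem 4.1.** *In every $p$-coin, some party has an undetectable strategy that changes the distribution of the other party's output. No bit commitment is both sealing and binding.*

Call two sets $\mathcal X,\mathcal Y\subseteq\mathbb R^2_{\ge0}$ *compatible* if both contain $\mathbf 1$ and $\mathbb E[xy]\le1$ for all $x\in\mathcal X$, $y\in\mathcal Y$. Including $\mathbf 1$ costs nothing in the next theorem, since $\mathrm{val}_A(\mathbf 1)=\mathrm{val}_B(\mathbf 1)=1$ in every $p$-coin.

**Theorem 4.2.** *Let $\mathcal X,\mathcal Y\subseteq\mathbb R^2_{\ge0}$ both contain $\mathbf 1$. They are compatible if and only if, for every $\varepsilon>0$, there is a $p$-coin with*
$$\mathrm{val}_B(x)\le1+\varepsilon\ \text{ for all }x\in\mathcal X,\qquad \mathrm{val}_A(y)\le1+\varepsilon\ \text{ for all }y\in\mathcal Y.$$

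**Theorem 4.3.** *For every $\varepsilon>0$, there is a fair coin in which the honest party's output probabilities $q_0,q_1$ satisfy $q_0^2+q_1^2\le\frac12+\varepsilon$ against every cheater. For every $\Lambda\ge0$, the values of these coins approach*
$$\mathrm{CF}(\Lambda)=\sqrt{\Lambda^2+\Lambda+\tfrac12}-\Lambda.$$

**Theorem 4.4.** *For every $\Lambda>0$, we have $\mathrm{BC}(\Lambda)\le\sqrt{\Lambda^2+\Lambda+1}-\Lambda$. As $\Lambda\to\infty$,*
$$\mathrm{BC}(\Lambda)=\frac12+\frac3{8\Lambda}+O(\Lambda^{-2}).$$

It helps to read these results together. Some undetectable advantage is always present, but it can be made arbitrarily small. In the coins of Theorem 4.3, achieving $q_0-q_1=\delta$ requires being caught with probability at least $1-\sqrt{1+2\varepsilon-\delta^2}$. Theorem 4.1 says that $\varepsilon$ cannot be zero. Theorem 4.2 also contains Mochon's theorem on weak coin flipping, as the case of uniform $p$ with $\mathcal X=\{\mathbf 1,(0,2)\}$ and $\mathcal Y=\{\mathbf 1,(2,0)\}$.

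Our positive results are existence statements, and give no bound on the number of rounds. We do not determine $\mathrm{BC}(\Lambda)$ exactly. Protocols with unboundedly many rounds, infinite-dimensional honest registers, or relativistic constraints are outside the model.

## 5 No Protocol is Cheat Sensitive

We first isolate the deviations that stay within the honest support. For a state $\rho$, let $\mathcal S(\rho)$ be the real vector space of Hermitian operators $\Delta$ such that $-C\rho\preceq\Delta\preceq C\rho$ for some $C$. Define subspaces $D_t^A\subseteq\mathcal S(\alpha_t)$ by $D_0^A=\{0\}$ and
$$D_t^A=\begin{cases}\{\operatorname{Tr}_M(U_t\Delta U_t^\dagger):\Delta\in D^A_{t-1}\}&\text{if Alice sends at step }t,\\[2pt] \{\Delta\in\mathcal S(\alpha_t):\operatorname{Tr}_M\Delta\in D^A_{t-1}\}&\text{if she receives.}\end{cases}$$
In the first case, the inclusion in $\mathcal S(\alpha_t)$ holds because the map is positive and takes $\alpha_{t-1}$ to $\alpha_t$. Define $D_t^B$ symmetrically.

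**Observation 5.1.** *For every $\Delta\in D^A_T$ and all small $\eta>0$, Bob has two strategies that leave Alice in the states $\alpha_T+\eta\Delta$ and $\alpha_T-\eta\Delta$.*

*Proof.* By definition, $\Delta$ is the last term of a sequence $\Delta_t\in\mathcal S(\alpha_t)$ that satisfies (1) and starts at $\Delta_0=0$. Every $\Delta_t$ therefore has trace zero. For small $\eta$, all of the finitely many operators $\alpha_t\pm\eta\Delta_t$ are density operators, and Fact 2.3 applies. ∎

A Hermitian operator $X$ on Alice's registers is *fixed at time $t$* if $\operatorname{Tr}(X\Delta)=0$ for every $\Delta\in D^A_t$. The definition for Bob is symmetric. Write $\langle\cdot\rangle_t$ for expectation in $\psi_t$.

**Lemma 5.2.** *If Alice's operator $X$ and Bob's operator $Y$ are both fixed at time $t$, then $\langle X\otimes Y\rangle_t=\langle X\rangle_t\langle Y\rangle_t$.*

*Proof.* We use induction on $t$. At time $0$ the state is a product. For $t\ge1$, assume by symmetry that Alice sends $M$ at step $t$. We move both operators back one step.

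For Alice, set $X^-=U_t^\dagger(X\otimes I_M)U_t$. It is fixed at time $t-1$, by the definition of $D^A_t$.

For Bob, consider the linear map on $\mathcal S(\beta_t)$ that takes $\Delta$ to $\operatorname{Tr}_M\Delta$ modulo $D^B_{t-1}$. Its kernel is $D^B_t$. The functional $\Delta\mapsto\operatorname{Tr}(Y\Delta)$ vanishes on this kernel, so it factors through the map. Extending it from the image to the whole quotient space gives a Hermitian operator $Y^-$, fixed at time $t-1$, such that
$$\operatorname{Tr}(Y\Delta)=\operatorname{Tr}\big((I_M\otimes Y^-)\Delta\big)\qquad\text{for all }\Delta\in\mathcal S(\beta_t).\tag{3}$$

Now let $\Delta_X=\operatorname{Tr}_{\text{Alice}}\big[(X\otimes I)|\psi_t\rangle\langle\psi_t|\big]$. This operator is Hermitian and lies between $-\|X\|\beta_t$ and $\|X\|\beta_t$, so it belongs to $\mathcal S(\beta_t)$. Therefore
$$\begin{aligned}\langle X\otimes Y\rangle_t&=\langle X\otimes I_M\otimes Y^-\rangle_t\\&=\langle X^-\otimes Y^-\rangle_{t-1}\\&=\langle X^-\rangle_{t-1}\langle Y^-\rangle_{t-1}\\&=\langle X\rangle_t\langle Y\rangle_t.\end{aligned}$$
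The first line is (3) with $\Delta=\Delta_X$. The second uses $\psi_t=U_t\psi_{t-1}$, and the third is the induction hypothesis. The last uses the definition of $X^-$ and (3) with $\Delta=\beta_t$. ∎

*Proof of Theorem 4.1.* In a $p$-coin, let $X$ and $Y$ be the projectors onto output $0$ for Alice and for Bob. Then $\langle X\otimes Y\rangle_T=p_0\ne p_0^2$, so one of them is not fixed. Say $\operatorname{Tr}(X\Delta)\ne0$ for some $\Delta\in D_T^A$. Bob's two strategies from Observation 5.1 move the probability of output $0$ in opposite directions. Both leave Alice's state within the support of $\alpha_T$, where $\bot$ has probability zero. Hence both are undetectable.

Given a commitment, build a fair coin as follows. Alice commits to a uniform bit $b$, Bob sends a uniform bit $g$, and they run the reveal phase. Each outputs the XOR of $g$ and the revealed bit, unless the commitment tells them to output $\bot$. Some party can bias this coin undetectably.

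If it is Bob, then $\Pr[g=b]\ne\frac12$. Honest Alice's actions in the commitment do not depend on $g$. So Bob can measure $g$ himself and keep it as his guess, which violates sealing.

If it is Alice, her strategy consists of one commit phase and two continuations, one for each value of $g$. Both are undetectable. Writing $b'$ for the bit Bob accepts, we have
$$\tfrac12\ne\Pr[b'=g]=\tfrac12+\tfrac12\big(\Pr[b'=0\mid g=0]-\Pr[b'=0\mid g=1]\big),$$
which violates binding. ∎

The argument also covers coins in which honest parties sometimes err or output $\bot$, provided their outputs remain correlated. The two strategies of Observation 5.1 average to the honest one. So at least one of them changes the output distribution without raising the probability of $\bot$ above its honest level.

## 6 Kitaev's Inequality is Tight for All Payoffs

We now prove Theorems 4.2 and 4.3. The main step is the following finite version, which also provides the tests needed in Section 7.

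**Proposition 6.1.** *Let $\mathcal X,\mathcal Y\subset(0,\infty)^2$ be finite and compatible, and let $\varepsilon>0$.*

1. *There is a $p$-coin with $\mathrm{val}_B(x),\mathrm{val}_A(y)\le1+\varepsilon$ for all $x\in\mathcal X$, $y\in\mathcal Y$.*
2. *There is a $p$-test with the following guarantee. If honest Alice's qubit starts in state $\rho$, then, whatever Bob holds and does, she accepts with probability at most $(1+\varepsilon)\sum_c\rho_{cc}/x(c)$ for every $x\in\mathcal X$. The same holds for honest Bob and every $y\in\mathcal Y$.*

### 6.1 Point Games in Many Dimensions

A *configuration* is a finitely supported nonnegative measure on $(0,\infty)^d$. We write $[z]$ for a unit mass at $z$. If $Z\succ0$ has eigenprojectors $P_z$, the *spectral measure* of a pair $(Z,\phi)$ is $\sum_z\|P_z\phi\|^2[z]$. Our games run forward in time, opposite to the convention of [Moc07].

**Definition 6.2 (Move).** A *move* replaces $\kappa+\mu$ by $\kappa+\nu$, where $\kappa$ is any configuration and $\mu,\nu$ lie on one line parallel to a coordinate axis. Along that line, $\mu$ and $\nu$ must be the spectral measures of pairs $(Z,\phi)$ and $(Z',\phi')$ for which there is a linear map $K$ with
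$$\|\phi\|=\|\phi'\|,\qquad K\phi=\phi',\qquad K^\dagger K\preceq I,\qquad K^\dagger Z'K\preceq Z.$$
We write $\mu\Rightarrow\nu$ if finitely many moves lead from $\mu$ to $\nu$.

The relation $\Rightarrow$ is preserved by sums, by scaling masses, and by scaling coordinates. We use two more properties.

*Splitting.* A unit mass can move to any probability distribution on an axis-parallel line through it, provided the mean of that coordinate does not increase. To see this, take $Z$ one-dimensional, $\phi=1$, and $K:1\mapsto\phi'$. In particular, coordinates can always be lowered.

*Reversal.* Let $\mu^{-1}$ be the image of $\mu$ under inversion of every coordinate. If $\mu\Rightarrow\nu$, then $\nu^{-1}\Rightarrow\mu^{-1}$. Indeed, each move is reversed by $K^\dagger$. We have $K^\dagger\phi'=\phi$ because the contraction $K$ preserves the norm of $\phi$. We have $KZ^{-1}K^\dagger\preceq Z'^{-1}$ because $\|Z'^{1/2}KZ^{-1/2}\|\le1$.

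To turn a game into a protocol, assign each coordinate to one party. Write points as $(u,v)$, where $u$ is Alice's part and $v$ is Bob's, and let
$$|\mu\rangle=\sum_{u,v}\sqrt{\mu(u,v)}\,|u\rangle|v\rangle.$$
A *monomial* of a party is the product of a subset of that party's coordinates, viewed as a diagonal operator on that party's register.

**Lemma 6.3.** *If $\mu\Rightarrow\nu$, there is a protocol in which honest parties transform $|\mu\rangle$ into $|\nu\rangle$ and never abort. Against any cheater, every monomial $X$ of the honest party satisfies $\operatorname{Tr}(X\rho_{\rm out})\le\operatorname{Tr}(X\rho_{\rm in})$. Here $\rho_{\rm in}$ is that party's initial state, which may be arbitrary, and $\rho_{\rm out}$ is the subnormalized final state on not aborting.*

*Proof.* Index the registers by the finitely many $u$ and $v$ that occur in the game. It suffices to implement one move, say along a coordinate of Alice, on a line where $v=v_0$. Taking a direct sum of $K$ with an identity, we may assume that the move involves all the mass on this line.

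Identify the relevant basis vectors of Alice's register with positions $z$ on the line. Set $J|z\rangle=P_z\phi/\|P_z\phi\|$ at positions of positive mass, and $J|z\rangle=0$ at the others. Define $J'$ in the same way from $(Z',\phi')$. The contraction $\hat K=J'^\dagger KJ$ takes the old amplitudes on the line to the new ones. If $\hat Z=\sum_z z|z\rangle\langle z|$, then $J'\hat ZJ'^\dagger\preceq Z'$, so
$$\hat K^\dagger\hat Z\hat K\preceq J^\dagger K^\dagger Z'KJ\preceq J^\dagger ZJ\preceq\hat Z.$$
Extend $\hat K$ by the identity to the rest of Alice's register. On the line, each of her monomials is a multiple of $I$ or of $\hat Z$. Hence $\hat K^\dagger X\hat K\preceq X$ for all of them.

The move takes two messages.

- Bob coherently writes the indicator of $v=v_0$ into a fresh qubit and sends it.
- Alice applies $\hat K$ controlled on this qubit, as one outcome of a measurement, and aborts on the other outcome. She returns the qubit.
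- Bob adds the indicator again, measures the qubit, and aborts unless it is $0$.

Honest parties obtain the desired state. Its norm is unchanged, so they never abort. Honest Alice's guarantee follows from $\hat K^\dagger X\hat K\preceq X$. Honest Bob uses his register only as a control, so the diagonal entries of his subnormalized state cannot increase. ∎

The next lemma tells us when a game exists.

**Lemma 6.4.** *Let $\mu$ be a configuration of mass one such that $\int F\,d\mu\le F(\mathbf 1)$ for every nonnegative SOM function $F$. Then $[r\mathbf 1]\Rightarrow\mu$ for every $r>1$.*

*Proof.* The hypothesis extends to all SOM functions $F$: apply it to $F(z+\eta\mathbf 1)-F(\eta\mathbf 1)$ and let $\eta\to0$.

*Step 1: moving a little mass.* For any points $a,z$ and all sufficiently small $\delta>0$,
$$[ra]\Rightarrow(1-\delta)[a]+\delta[z],\qquad(1-\delta)[ra]+\delta[z]\Rightarrow[a].\tag{4}$$
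For the first relation we may assume $z\ge ra$, since we can lower it afterwards. Let $w^k$ agree with $z$ in the first $k$ coordinates and with $ra$ in the others. Splitting sends any sufficiently small fraction of the mass at $w^{k-1}$ to $w^k$, while lowering coordinate $k$ of the remainder to $a_k$. We then lower that remainder to $a$. Doing this for $k=1,\dots,d$ proves the first relation. The second follows by reversal.

*Step 2: separation.* Let $\mathcal V$ be the space of finitely supported signed measures of total mass zero. It contains the convex cone $\mathcal C=\{\kappa-\kappa':\kappa\Rightarrow\kappa'\}$. Let $e=[r\mathbf 1]-[\mathbf 1]\in\mathcal C$. By (4), $e\pm\delta([\mathbf 1]-[z])\in\mathcal C$ for every $z$ and small $\delta$. These directions span $\mathcal V$, so $e$ is in the algebraic interior of $\mathcal C$.

Suppose $[r\mathbf 1]-\mu\notin\mathcal C$. The algebraic Hahn–Banach theorem gives a nonzero linear functional that is nonnegative on $\mathcal C$ and nonpositive at $[r\mathbf 1]-\mu$. It is strictly positive at the interior point $e$. Every linear functional on $\mathcal V$ is integration against some function $F$. The moves with $K=I$ show that this $F$ is SOM. But then $\int F\,d\mu\ge F(r\mathbf 1)>F(\mathbf 1)$, a contradiction.

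Thus $[r\mathbf 1]-\mu=\kappa-\kappa'$ for some $\kappa\Rightarrow\kappa'$, where we may take $\kappa\neq0$. It follows that
$$[r\mathbf 1]+\kappa\Rightarrow[r\mathbf 1]+\kappa'=\mu+\kappa.\tag{5}$$

*Step 3: removing the catalyst.* Let $\hat\kappa$ be $\kappa$ normalized to mass one. Let $\mu'$ be $\mu$ with all coordinates divided by $r$. For small $\delta$,
$$[r^2\mathbf 1]\ \Rightarrow\ (1-\delta)[r\mathbf 1]+\delta\hat\kappa\ \Rightarrow\ (1-\delta)\mu+\delta\hat\kappa\ \Rightarrow\ \mu'.$$
The first and last steps are averages of finitely many instances of (4). The middle step applies (5) $N$ times with masses scaled by $(1-\delta)/N$, where $N$ is large enough that $\kappa/N\le\delta\hat\kappa$. Rescaling gives $[r^3\mathbf 1]\Rightarrow\mu$, and $r>1$ was arbitrary. ∎

### 6.2 An Inequality Along Chains

To apply Lemma 6.4, we need an inequality valid for all SOM functions. It comes from merging two variables into one. The following lemma is proved in Appendix A.

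**Lemma 6.5.** *If $f\ge0$ is SOM on $(0,\infty)^2$ and $a,b\ge0$ are not both zero, then*
$$w\mapsto f\Big(a+bw,\ \frac{w}{a+bw}\Big)$$
*is operator monotone.*

The *slope* of a vector $t\in(0,\infty)^2$ is $t(1)/t(0)$.

**Corollary 6.6.** *Let $H\ge0$ be SOM on $(0,\infty)^n$, and set*
$$G(\tau_0,\dots,\tau_n)=\tau_0\,H(\tau_1/\tau_0,\dots,\tau_n/\tau_{n-1}).$$
*If $t_0,\dots,t_n\in(0,\infty)^2$ have nondecreasing slopes, then*
$$\sum_cp_c\,G(t_0(c),\dots,t_n(c))\le G(\mathbb E[t_0],\dots,\mathbb E[t_n]).$$

*Proof.* For $n=0$, the function $G$ is linear. For $n=1$, it is the perspective of a concave function, and so is concave.

For $n\ge2$, the order of the slopes gives $t_1=at_0+bt_2$ with $a,b\ge0$. Then also $\mathbb E[t_1]=a\mathbb E[t_0]+b\mathbb E[t_2]$. Substitute $\tau_1=a\tau_0+b\tau_2$ in $G$, and put $w=\tau_2/\tau_0$. The first two arguments of $H$ become $a+bw$ and $w/(a+bw)$. By Lemma 6.5, the result is a nonnegative SOM function of $n-1$ variables. Apply induction to $t_0,t_2,\dots,t_n$. ∎

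### 6.3 From Payoffs to Protocols

*Proof of Proposition 6.1.* Call a pair $(x,y)$ *tight* if $\mathbb E[xy]=1$. Scale up each $x\in\mathcal X$ as far as compatibility allows, and then do the same for each $y\in\mathcal Y$. This leaves $\mathbf 1$ unchanged and only strengthens both claims. Now every vector belongs to a tight pair.

*Building a chain.* For tight pairs $(x,y),(x',y')\in\mathcal X\times\mathcal Y$,
$$\begin{aligned}0&\le\mathbb E[xy]\,\mathbb E[x'y']-\mathbb E[xy']\,\mathbb E[x'y]\\&=p_0p_1\big(x(0)x'(1)-x(1)x'(0)\big)\big(y(0)y'(1)-y(1)y'(0)\big).\end{aligned}$$
The inequality is compatibility, and the equality follows by expanding. So the two slopes never move in opposite directions. We can therefore list the tight pairs with both slopes nondecreasing.

Consider consecutive pairs $(x,y)$ and $(x',y')$. We have $\mathbb E[x(y-y')]\ge0\ge\mathbb E[x'(y-y')]$. Hence a suitably rescaled convex combination $x''$ of $x$ and $x'$ satisfies $\mathbb E[x''y]=\mathbb E[x''y']=1$. Its slope lies between those of $x$ and $x'$. Insert $(x'',y)$ and $(x'',y')$ between the two pairs.

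We obtain tight pairs $(x_0,y_0),\dots,(x_n,y_n)$ in which consecutive pairs share a member. The products $t_k=x_ky_k$ have mean one and nondecreasing slopes. For some $j$, we have $x_j=y_j=\mathbf 1$.

*Choosing coordinates.* For $k=1,\dots,n$, set
$$z_k=t_{k-1}/t_k\quad(k\le j),\qquad z_k=t_k/t_{k-1}\quad(k>j).$$
Give coordinate $k$ to Alice if $y_k=y_{k-1}$, and to Bob otherwise. Let $z(c)=(z_1(c),\dots,z_n(c))$. Telescoping from index $j$ shows that each $x_i(c)$ is the value at $z(c)$ of a monomial of Alice, the same monomial for both $c$. Likewise, each $y_i$ is given by a monomial of Bob.

Let $F\ge0$ be SOM. By the remark after (2), the function
$$H(w_1,\dots,w_n)=w_1\cdots w_j\,F(1/w_1,\dots,1/w_j,w_{j+1},\dots,w_n)$$
is also nonnegative and SOM. Since $t_j=\mathbf 1$ and every $t_k$ has mean one, Corollary 6.6 reads
$$p_0F(z(0))+p_1F(z(1))\le F(\mathbf 1).$$
Give each party one more coordinate, equal to $1$ at $z(0)$ and $1/2$ at $z(1)$. The inequality survives by monotonicity, and each party's coordinates now determine $c$. Let $d=n+2$ and $\mu=p_0[z(0)]+p_1[z(1)]$. Choose $r>1$ with $r^d\le1+\varepsilon$. Lemma 6.4 gives $[r\mathbf 1]\Rightarrow\mu$.

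*The coin.* The state of the configuration $[r\mathbf 1]$ is a product, so the parties prepare it locally. They run the protocol of Lemma 6.3 and measure their registers to find $c$. An abort or any other result gives $\bot$. Every monomial starts with value at most $r^d$, which proves the first claim.

*The test.* By reversal, $\mu^{-1}\Rightarrow[\mathbf 1/r]$. Each party relabels the basis state $|c\rangle$ as its own part of the point $1/z(c)$. They run the protocol of Lemma 6.3, and each accepts if it has not aborted and finds its part of $\mathbf 1/r$. The monomial belonging to $x$ starts with expectation $\sum_c\rho_{cc}/x(c)$, and has value at least $r^{-d}$ on acceptance. The same holds on Bob's side, which proves the second claim. ∎

*Proof of Theorem 4.2.* If the coins exist, Lemma 2.4 gives $\mathbb E[xy]\le(1+\varepsilon)^2$ for every $\varepsilon$, so the sets are compatible.

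Conversely, compatible sets are bounded, since their members have mean at most one. Take finite $\eta$-nets of both sets in the maximum norm, each containing $\mathbf 1$. Replace each net vector $x$ by $(x+\eta\mathbf 1)/(1+\eta)$. The resulting sets are finite, positive and compatible. Every original vector is at most $1+\eta$ times a new one. Apply Proposition 6.1, with $\eta$ and its error sufficiently small. ∎

*Proof of Theorem 4.3.* Take $p$ uniform and $\mathcal X=\mathcal Y=\{x\ge0:\mathbb E[x^2]\le1\}$. These sets are compatible by Cauchy–Schwarz. So for every $\eta>0$ there is a fair coin with
$$\mathrm{val}_A(x),\ \mathrm{val}_B(x)\le(1+\eta)\sqrt{\mathbb E[x^2]}\qquad\text{for all }x\ge0.$$
Taking $x=(q_0,q_1)$ gives $q_0^2+q_1^2\le(1+\eta)^2/2$.

Adding $\Lambda$ to all payoffs turns the game with fines into the payoff vector $x=(\Lambda+1,\Lambda)$ or its mirror image. For this vector, $\mathbb E[x^2]=\Lambda^2+\Lambda+\frac12$. Letting $\eta\to0$ gives the upper bound on $\mathrm{CF}(\Lambda)$. Lemma 2.4 with $y=x$ gives the matching lower bound. ∎

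## 7 Guarantees and Limitations of Commitments with Fines

Throughout this section, let $\lambda=1/(2\Lambda+1)$. We add $\Lambda$ to all payoffs and divide by $\Lambda+\frac12$. A win is then worth $1+\lambda$, a loss $1-\lambda$, and being caught $0$. A rescaled value $V$ corresponds to the original value $(\Lambda+\frac12)V-\Lambda$.

### 7.1 Repairing the Strawman

**Proposition 7.1.** *For all $\Lambda,\varepsilon>0$, there is a test with which the qutrit commitment has rescaled value at most $(1+\varepsilon)\sqrt{1+3\lambda^2}$.*

*Proof.* Set $m=\sqrt{1+3\lambda^2}$, $m_\pm=m\pm2\lambda$ and $w_\pm=1\pm\lambda$. All are positive, with $m_++m_-=2m$ and $m_+m_-=w_+w_-$. Define
$$x_\pm=\Big(\frac{w_\pm}{m},\frac{w_\pm}{m_\pm}\Big),\qquad y_\pm=\Big(\frac{w_\pm}{m_\pm},\frac{w_\pm}{m}\Big).$$
We check that $\{\mathbf 1,x_+,x_-\}$ and $\{\mathbf 1,y_+,y_-\}$ are compatible for uniform $p$.

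- With $l=\pm\lambda$, the condition $\mathbb E[x_\pm]=\mathbb E[y_\pm]\le1$ rearranges to $m(1-l)\le1-l+2l^2$. Both sides are positive, and the square of the right side exceeds that of the left by $l^2(1+l)^2$.
- By the AM–GM inequality, $\mathbb E[x_\pm y_\pm]=x_\pm(0)x_\pm(1)\le\mathbb E[x_\pm]^2\le1$.
- Finally, $\mathbb E[x_\pm y_\mp]=w_+w_-(m_++m_-)/(2m\,m_+m_-)=1$.

Use the test of Proposition 6.1 for these sets. If the honest party's qubit enters the test in a subnormalized state $\rho$, then
$$\begin{aligned}w_\pm\Pr[\text{Alice accepts}]&\le(1+\varepsilon)(m\rho_{00}+m_\pm\rho_{11}),\\ w_\pm\Pr[\text{Bob accepts}]&\le(1+\varepsilon)(m_\pm\rho_{00}+m\rho_{11}).\end{aligned}$$

Suppose Bob cheats. His guess comes from a measurement $\{E_0,E_1\}$ on the qutrit. For input $b$ and guess $g$, Alice's subnormalized qubit has diagonal $\frac12(\langle b|E_g|b\rangle,\langle2|E_g|2\rangle)$. Apply the first bound with sign $+$ when $g=b$ and sign $-$ otherwise. Averaging over $b$ and summing over $g$ bounds his payoff by
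$$(1+\varepsilon)\Big(\frac m2+\frac{m_++m_-}4\Big)=(1+\varepsilon)m.$$

Suppose Alice cheats. Let $\sigma$ be the state of the qutrit after the commit phase. Given the target $c$, her announcement splits $\sigma$ into two positive parts, one for each announced bit. Apply the second bound to each part, with sign $+$ when she announces $c$. Her payoff is at most
$$(1+\varepsilon)\big(m_+\sigma_{cc}+m_-\sigma_{1-c,1-c}+m\,\sigma_{22}\big).$$
The average over $c$ is $(1+\varepsilon)m$. ∎

### 7.2 Limits of Deterrence for Every Commitment

We now show that no protocol does substantially better, however its two phases are organized. The proof takes certificates for both cheaters at the end of the commit phase, and evaluates Lemma 2.4 on a perturbation of the honest state.

**Proposition 7.2.** *Every commitment has rescaled value $V$ with $V^2\ge1+3\lambda^2-O(\lambda^3)$ as $\lambda\to0$. The implied constant is absolute.*

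*Proof.* It suffices to prove the bound for every $V$ strictly larger than the value. We may assume $V\le1+2\lambda^2$.

Write bits as signs. Let Alice hold her input $s$ in a qubit prepared in uniform superposition and used only as a control. This is equivalent to a uniformly random input. Let $S$ be the observable that reads this sign. The honest state after the commit phase is
$$\Psi=(\Psi_++\Psi_-)/\sqrt2,\qquad S\Psi_s=s\Psi_s.$$
Let $\Pi$ project onto the span of $\Psi_+$ and $\Psi_-$. The vectors $\Psi$ and $S\Psi$ form an orthonormal basis of this span. We write $\langle\cdot\rangle$ for expectation in $\Psi$, and omit identity factors.

*Step 1: certificates.* To describe Bob's game, let honest Alice receive and store his guess $g$ between the phases. To describe Alice's game, let honest Bob draw the target $c$, store it, and send her a copy. In each game, take a certificate of value at most $V$.

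The stored sign is untouched during the reveal phase. So compressing the later operators of a certificate sequence to one value of that sign gives a certificate for the reveal phase. We obtain an operator $X$ on Alice's side that certifies Bob's payoff for *both* guesses $g$. We also obtain operators $Y_c$ on Bob's side that certify Alice's payoff for target $c$. The earlier parts of the two sequences certify $X$ and $(Y_++Y_-)/2$ for the commit phase.

Put $Z_c=X\otimes Y_c$. Lemma 2.4, applied to the commit phase, gives
$$\langle X\rangle\le V,\qquad\tfrac12\sum_c\langle Y_c\rangle\le V,\qquad\tfrac12\sum_c\langle Z_c\rangle\le V^2.\tag{6}$$
An honest reveal phase takes $\Psi_s$ to an eigenvector of both payoff operators, with eigenvalues $1+\lambda gs$ and $1+\lambda cs$. Lemma 2.4, applied to the reveal phase, therefore gives
$$X\succeq\Pi,\qquad Y_c\succeq(I+\lambda cS)\Pi,\qquad Z_c\succeq(1-\lambda^2)\Pi.\tag{7}$$
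For the first inequality we averaged over $g$, and for the third we took $g=-c$.

If $Z\succ0$ and $Z\succeq w|\phi\rangle\langle\phi|$ with $w>0$, then $\langle\phi|Z^{-1}|\phi\rangle\le1/w$. Hence $\langle X^{-1}\rangle\le1$. Since $Y_c$ commutes with $S$, averaging over $s$ also gives $\langle Y_c^{-1}\rangle\le1/(1-\lambda^2)$. With $\gamma(z)=z+1/z-2\ge0$, we conclude that
$$\langle\gamma(X)\rangle=O(\lambda^2),\qquad\langle\gamma(Y_c)\rangle=O(\lambda^2).\tag{8}$$
Moreover, $\langle(I+cS)Y_c\rangle=\langle\Psi_c|Y_c|\Psi_c\rangle\ge1+\lambda$. Together with (6), this yields
$$\tfrac12\big(\langle SY_+\rangle-\langle SY_-\rangle\big)\ge\lambda-2\lambda^2.\tag{9}$$

*Step 2: the perturbed state.* Let $h(z)=(z-1)/\max(1,z)$ and $\varphi=1-2h$. Then
$$z\varphi(z)^2\le z+2\varphi(z)-2.$$
Indeed, equality holds for $z\ge1$, and the right side exceeds the left by $4(1-z)^3$ for $z<1$.

Put $a_c=\langle\varphi(Z_c)\rangle$ and $j_c=\operatorname{Re}\langle S\,h(Z_c)\rangle$. Evaluate the last inequality of (7) on the vector $\varphi(Z_c)\Psi$. Since $\langle S\rangle=0$, we get
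$$\langle Z_c\rangle+2a_c-2\ \ge\ \langle Z_c\,\varphi(Z_c)^2\rangle\ \ge\ (1-\lambda^2)(a_c^2+4j_c^2).$$
Minimizing over $a_c$ gives
$$\langle Z_c\rangle\ge2-\frac1{1-\lambda^2}+4(1-\lambda^2)j_c^2.\tag{10}$$

*Step 3: separating $j_+$ from $j_-$.* We use three scalar inequalities:
$$h(z)^2\le\gamma(z),\qquad|h(z)-(z-1)|\le\gamma(z),\qquad|h(xy)-h(x)-h(y)|\le|h(x)h(y)|.$$
The first two follow from $\gamma(z)=(z-1)^2/z$. For the third, symmetry and $h(1/z)=-h(z)$ leave two cases. If $x,y\ge1$, it is an equality. If $y\le1\le xy$, its left side is $|h(y)|\,h(xy)\le|h(y)|\,h(x)$.

Thus $h(Z_c)=h(X)+h(Y_c)+h(Y_c)R_c$, where $R_c$ is a function of the commuting operators $X$ and $Y_c$ with $|R_c|\preceq|h(X)|$. Because $S$ is unitary and commutes with $Y_c$,
$$|\langle S\,h(Y_c)R_c\rangle|\le\|h(Y_c)\Psi\|\,\|h(X)\Psi\|=O(\lambda^2),$$
by (8). Similarly, $\langle S\,h(Y_c)\rangle=\langle SY_c\rangle+O(\lambda^2)$. Hence
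$$j_c=\operatorname{Re}\langle S\,h(X)\rangle+\langle SY_c\rangle+O(\lambda^2).$$
The first term does not depend on $c$, so (9) gives $j_+-j_-\ge2\lambda-O(\lambda^2)$. Finally,
$$\begin{aligned}V^2&\ge2-\frac1{1-\lambda^2}+2(1-\lambda^2)(j_+^2+j_-^2)\\&\ge2-\frac1{1-\lambda^2}+(1-\lambda^2)(j_+-j_-)^2\\&\ge1+3\lambda^2-O(\lambda^3).\end{aligned}$$
The first line combines (6) and (10). The second is Cauchy–Schwarz, and the third substitutes our bound on $j_+-j_-$. ∎

*Proof of Theorem 4.4.* We have $(\Lambda+\frac12)\sqrt{1+3\lambda^2}=\sqrt{\Lambda^2+\Lambda+1}$, so Proposition 7.1 gives the upper bound as $\varepsilon\to0$. Together, the two propositions show that the optimal rescaled value is $1+\frac32\lambda^2+O(\lambda^3)$. Undoing the rescaling gives $\frac12+\frac3{8\Lambda}+O(\Lambda^{-2})$. ∎

## A Proof of Lemma 6.5

If $a=0$ or $b=0$, one argument of $f$ is constant and the claim is immediate. Assume $a,b>0$. We first extend $f$ to two complex variables, using the Fourier argument behind the classical flat tube theorem of Malgrange and Zerner. We then check the sign of its imaginary part.

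**Growth.** Fix $0<\theta<\pi$. If $|\arg x|\le\theta$ and $\ell>0$, then $|x+\ell|\ge\cos(\theta/2)(|x|+\ell)$. Using (2) in each variable, we obtain
$$|f(x,y)|\le C_\theta\max(1,|x|)\max(1,|y|)\tag{11}$$
whenever one variable is positive and the other has argument in $[-\theta,\theta]$.

**Extension.** For real $s,t$, let $F(s,t)=f(e^s,e^t)$ and $F_0(s,t)=e^{-s^2-t^2}F(s,t)$. The function $F_0$ is continuous and integrable. In its Fourier integral, (11) allows us to shift the contour of either variable by $\pm i\theta$ while keeping the other real. Hence, for every $\theta<\pi$,
$$|\hat F_0(\xi,\zeta)|\le C'_\theta\,e^{-\theta\max(|\xi|,|\zeta|)}.$$
Fourier inversion now extends $F_0$, and therefore $F$, holomorphically to
$$\Omega=\{(s,t)\in\mathbb C^2:|\operatorname{Im}s|+|\operatorname{Im}t|<\pi\}.$$
The extension of $F_0$ is bounded on each region $|\operatorname{Im}s|+|\operatorname{Im}t|\le\theta<\pi$. When one variable is real, the identity theorem shows that $F$ agrees with the one-variable extension from Theorem 2.5.

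**Positivity.** Fix $(s,t)\in\Omega$ with $\operatorname{Im}s,\operatorname{Im}t>0$, and let $\theta=\operatorname{Im}(s+t)<\pi$. Consider
$$k(\omega)=F(\omega,\ s+t-\omega),\qquad0\le\operatorname{Im}\omega\le\theta.$$
On each boundary line of this strip, one argument of $F$ is real and the other has imaginary part $\theta$. There we have $\operatorname{Im}k\ge0$ by Theorem 2.5, and $|k(\omega)|=O(e^{|\operatorname{Re}\omega|})$ by (11). Inside the strip, $|k(\omega)|\le\exp(O(1+|\omega|^2))$.

The function $k(\omega)/\cosh(\omega-i\theta/2)$ is holomorphic on the strip and bounded on its boundary. By the Phragmén–Lindelöf principle it is bounded throughout. Thus $|k(\omega)|=O(e^{|\operatorname{Re}\omega|})$ on the whole strip.

Choose $\kappa$ with $1<\kappa<\pi/\theta$. For any $\eta>0$, consider the harmonic function
$$\operatorname{Im}k(\omega)+\eta\operatorname{Re}\cosh\big(\kappa(\omega-i\theta/2)\big).$$
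Its second term is at least $\eta\cos(\kappa\theta/2)\cosh(\kappa\operatorname{Re}\omega)>0$. So the function is nonnegative on both boundary lines, and also wherever $|\operatorname{Re}\omega|$ is large. By the minimum principle it is nonnegative throughout the strip. Taking $\omega=s$ and $\eta\to0$ gives $\operatorname{Im}F(s,t)\ge0$.

**Conclusion.** If $w$ is in the upper half-plane, then $0<\arg(a+bw)<\arg w<\pi$. Hence $\log(a+bw)$ and $\log w-\log(a+bw)$ both have positive imaginary parts, and these sum to $\arg w<\pi$. The lower half-plane is symmetric. Therefore
$$w\mapsto F\big(\log(a+bw),\ \log w-\log(a+bw)\big)$$
is holomorphic on $\mathbb C\setminus(-\infty,0]$ and has nonnegative imaginary part on the upper half-plane. On $(0,\infty)$ it equals $f(a+bw,\,w/(a+bw))$. Theorem 2.5 completes the proof. ∎
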